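\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\bC}{\mathbb C}\newcommand{\bN}{\mathbb N}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}
\title{On the geography of log canonical volumes}
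\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq2$, we find the rate at which the volumes of $d$-dimensional log canonical varieties fill up the rational numbers. Let $\lambda_d$ be the inverse of the $d$-th function of the Ackermann hierarchy, so that $\lambda_2=\log^*$. Every fraction $p/q\geq C\lambda_d(q)$ is the volume of a log canonical $d$-fold with ample canonical class. This fails for the bound $\lambda_d(q)^{1/C}$, even for semi-log canonical pairs with standard coefficients. The second statement comes from a quantitative form of the descending chain condition for volumes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are complex, and our terminology is that of \cite{KM98}. For positive integers $d,I$ and a set $\cC\subset[0,1]$, we write
\begin{itemize}
\item $\Vol(d,\cC)$ for the set of volumes $\vol(K_X+B)$, where $(X,B)$ is a projective log canonical pair of dimension $d$, the divisor $K_X+B$ is big, and $B$ has coefficients in $\cC$;
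\item $\cC_I:=\{1-I/c\mid c\in\bZ,\ c\geq I\}\cup\{1\}$;
\item $\Sigma(d,I)$ for the set of nonempty finite sums of elements of $\Vol(d,\cC_I)$.
\end{itemize}
Thus $\cC_1$ is the set of standard coefficients, and every finite subset of $\bQ\cap[0,1]$ lies in some $\cC_I$. By normalisation, $\Sigma(d,I)$ contains the volumes of all stable semi-log canonical pairs of dimension $d$ with coefficients in $\cC_I$.

Two kinds of results are known about these sets. They are sparse, since they satisfy the descending chain condition (DCC) by Alexeev \cite{Ale94} and Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX14}. They also accumulate heavily. Every positive integer is an accumulation point of $\Vol(2,\{0\})$, and there are accumulation points of every finite order \cite{AL19}. Shao \cite{Shao} found accumulation points of infinite order in all dimensions $d\geq2$, and J.~Liu and Shao \cite{LS26} showed that $1/42$ is one for surfaces.

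These results leave open the basic question of geography: which rational numbers are volumes? In dimension one, with standard coefficients, this is a question about Egyptian fractions \cite{AB14}. It is governed by $\log\log q$, the number of unit fractions needed for denominator $q$; the upper bound, conjectured by Erd\H{o}s, is the subject of the recent preprint \cite{OAI26}. We find the function that replaces $\log\log q$ in each higher dimension.

\begin{definition}
Write $f^{\circ k}$ for the $k$-th iterate of a function $f$.
\begin{itemize}
\item[(1)] Put $A_1(n):=2^n$ and $A_{r+1}(n):=A_r^{\circ n}(1)$. Let $\lambda_r(q)$ be the least $n\geq1$ with $A_r(n)\geq q$.
\item[(2)] For $\cA\subset\bR_{>0}$ and a positive integer $q$, the \emph{last missing value} with denominator $q$ is
\[
\tau(\cA,q):=\sup\{x\in\tfrac1q\bZ\mid x\notin\cA\}.
\]
\end{itemize}
\end{definition}

For instance, $A_2(n)$ is a tower of $n$ twos and $\lambda_2=\log^*$. The function $\lambda_3$ counts iterations of $\log^*$.

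\begin{theorem}\label{main}
Let $d\geq2$ and $I\geq1$. There is a constant $C=C(d,I)$ such that every set $\cA$ with $\Vol(d,\{0\})\subset\cA\subset\Sigma(d,I)$ satisfies
\[
\lambda_d(q)^{1/C}\leq\tau(\cA,q)\leq C\lambda_d(q)
\]
for all sufficiently large $q$.
\end{theorem}

So each additional dimension raises the level in the Ackermann hierarchy by exactly one. We do not determine the optimal exponent on the left; see Question~\ref{linear}. The upper bound follows from an existence theorem which needs no boundary.

\begin{theorem}\label{existence}
For every $d\geq2$ there is a constant $C=C(d)$ with the following property. If $p,q$ are positive integers and $p/q\geq C\lambda_d(q)$, then there is a normal projective log canonical $d$-fold $X$ with $K_X$ ample and $K_X^d=p/q$.
\end{theorem}

The DCC implies that the volumes in a bounded range can be covered by finitely many intervals of arbitrarily small total length. The lower bound follows from a quantitative version of this fact.

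\begin{theorem}\label{sparse}
For every $d\geq2$ and $I\geq1$ there is an integer $C=C(d,I)$ with the following property. For all integers $v,N\geq2$, the set $\Sigma(d,I)\cap(0,v]$ is covered by at most $A_{d-1}^{\circ v^C}(N)$ intervals of total length at most $1/N$.
\end{theorem}

\begin{corollary}\label{gaps}
Let $\cA$ be as in Theorem~\ref{main}, and let $g(v)$ be the largest length of an open subinterval of $(v-1,v)$ disjoint from $\cA$. There is an integer $C=C(d,I)$ such that, for all large integers $v$,
\[
\frac1{A_d(v^C)}\leq g(v)\leq\frac1{A_d(\lfloor v/C\rfloor)}.
\]
\end{corollary}

\noindent\textbf{Structure of the proof.}
Shao \cite{Shao} lowers the volume of a surface by a chain of weighted blow-ups at a node of the boundary. We do this in any dimension, and we give a local model in which the boundary disappears afterwards (Proposition~\ref{varieties}). The weights run through a lexicographically decreasing sequence in $\bN^{d-1}$. In this way one point, at a bounded cost in volume, improves the approximation of a given number from scale $1/N$ to scale $1/A_{d-1}(N)$. After about $\lambda_d(q)$ such steps, a bounded number of two-dimensional modifications removes the remaining error exactly.

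For Theorem~\ref{sparse} we follow the reduction of \cite{Ale94,HMX13} to toroidal valuations over finitely many fixed pairs. We replace Noetherian induction and general resolution by an explicit construction with polynomially many strata (Proposition~\ref{models}). Valuations with large weights have little effect on the volume. The remaining ones form a sequence of controlled growth, whose length is bounded by an effective form of Dickson's lemma.

\medskip
Below, $C$ denotes a large constant depending only on $d$ and $I$, which may change from line to line. We write $|x|$ for the sum of the coordinates of a vector, $\|x\|$ for its maximum norm, $\Leb$ for Lebesgue measure, and $\den$ for the denominator of a rational number. The set $\bN$ contains $0$.

\section{Toric and toroidal constructions}

\subsection{Preliminaries}

\begin{definition}
Let $2\leq e\leq d$. A \emph{system} of dimension $e$ is a finite set $\cW$ of primitive vectors in $\bZ_{>0}^e$. It is \emph{closed} if, for each $i$, it contains a vector whose coordinates other than the $i$-th are all $1$. Put
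\begin{gather*}
\mu(\cW):=e!\,\Leb\{x\in\bR^e_{\geq0}\mid\langle w,x\rangle<1\text{ for some }w\in\cW\},\\
h(\cW):=\prod_{w\in\cW}2\|w\|.
\end{gather*}
\end{definition}

\begin{lemma}\label{denominators}
Let $\cW$ be a nonempty system and $h=h(\cW)$. Then $\mu(\cW)$ is rational and $\log\den\mu(\cW)\leq C(\log h)^{e+1}$. If $e=2$, then $\den\mu(\cW)\leq h^C$.
\end{lemma}
\begin{proof}
The number $1-\mu(\cW)$ is the normalised volume of the polytope defined by $x\geq0$, $|x|\leq1$ and $\langle w,x\rangle\geq1$ for $w\in\cW$. We may assume that it has nonempty interior. The coordinates of each vertex have a common denominator which is a determinant of $e$ facet normals. Triangulating without new vertices, we see that $\den\mu(\cW)$ divides the $e$-th power of the product of these determinants. Each is at most $e!\,h$, and there are at most $(\log_2h+e+1)^e$ vertices. If $e=2$, each facet contains only two vertices, so the product is at most $8h^2$.
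\end{proof}

The next formula is the local part of the volume computation in \cite[Section~3.1]{Shao}.

\begin{lemma}\label{chain}
Let $\cW=\{(p_i,q_i)\mid0\leq i\leq n\}$ be a system with $p_0>\dots>p_n$. Put $z_0=1/q_0$ and $z_i=(p_{i-1}-p_i)/(p_{i-1}q_i-p_iq_{i-1})$ for $i\geq1$. If $z_0\geq z_1\geq\dots\geq z_n>0$, then
\[
\mu(\cW)=\frac1{p_0q_0}+\sum_{i=1}^n\Bigl(\frac1{p_i}-\frac1{p_{i-1}}\Bigr)z_i.
\]
\end{lemma}
\begin{proof}
The line $p_ix+q_iz=1$ meets the preceding one at height $z_i$. As these heights do not increase, the $i$-th vector adds a triangle with base $[1/p_{i-1},1/p_i]$ and height $z_i$.
\end{proof}

\subsection{Construction of log canonical varieties}

\begin{proposition}\label{varieties}
There are positive integers $\alpha,b_0,\gamma_2,\gamma_d$ and nonnegative rational numbers $\beta_2,\beta_d$, depending only on $d$, with the following property. Let $\cW_1,\dots,\cW_k$ be closed systems of dimensions $e_j\in\{2,d\}$, where $k\geq1$, and let $b\geq b_0k$ be an integer. Then there is a normal projective log canonical $d$-fold with ample canonical class and volume
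\[
\alpha b-\sum_{j=1}^k\bigl(\beta_{e_j}+\gamma_{e_j}\mu(\cW_j)\bigr).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the local model.} Let $\cW$ be closed of dimension $e$. Let $s_1,s_2,\ldots=2,3,7,43,\dots$ be Sylvester's sequence, so that $1-\sum_{i\leq e}1/s_i=1/(s_1\cdots s_e)$. Define an affine map $m\colon\bR^e\to\bR^e$ by
\[
m_i(x)=s_ix_i-|x|+2.
\]
Its linear part has determinant $1$. The inverse matrix has the positive entries $\delta_{ij}/s_i+s_1\cdots s_e/(s_is_j)$. Consider the polyhedra
\begin{align*}
\Pi&=\{x\geq0\mid m_i(x)\geq0\text{ for all }i\},\\
Q&=\{x\geq0\mid m_i(x)\geq1\text{ for all }i,\ \langle w,x\rangle\geq1\text{ for all }w\in\cW\}.
\end{align*}

The point $m^{-1}(0)$ has negative coordinates, so each vertex of $\Pi$ has some $x_i=0$, and then $|x|\leq2$. The simplex $\{x\geq0,\ |x|\leq2\}$ lies in $\Pi$. Hence $m(\Pi)$ is the Newton polyhedron of the ideal
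\[
\fb=(z_1^2\cdots z_e^2,\ z_1^{2s_1},\dots,z_e^{2s_e}).
\]
For primitive $\nu\in\bN^e$, put
\[
a(\nu)=\min_{m(Q)}\nu-\min_{m(\Pi)}\nu\geq0.
\]
We claim that $a(\nu)=1$ if $\nu$ is a facet normal of $m(Q)$. As $\cW$ is closed, one of the inequalities defining $Q$ is $(t-1)x_i\geq1-|x|$ for some $t\geq1$. Adding $s_ix_i\geq|x|-1$ shows that the inequality $x_i\geq0$ is redundant. So every facet is given by $m_i=1$ or by $\langle w,x\rangle=1$. These functions have primitive linear parts and minimum $0$ on $\Pi$, which proves the claim.

Put $R=m(Q)-(1,\dots,1)\subset\bR^e_{\geq0}$. The polyhedron $Q$ contains the one attached to the system $\{(1,\dots,1)\}$. Since the inverse matrix above is positive, $\bR_{\geq0}^e\setminus R$ lies in a cube $[0,\kappa]^e$ independent of $\cW$. We take $\kappa\geq2s_d$ to be an integer. The simplex $\{x\geq0,\ |x|\leq1\}$ satisfies all the inequalities $m_i\geq1$. Therefore
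\begin{equation}\label{covolume}
\Leb(\bR_{\geq0}^e\setminus R)=\beta'_e+\mu(\cW)/e!,
\end{equation}
where $\beta'_e\in\bQ_{\geq0}$ depends only on $e$.

\emph{Step 2: the global model.} Let $Y=(\bP^1)^d$, with affine coordinates $y_1,\dots,y_d$. For $\cW_j$, apply Step 1 in the coordinates
\[
(z_1,\dots,z_{e_j})=(y_1-j,y_2,\dots,y_{e_j}).
\]
This gives a polyhedron $R_j$ and an ideal $\fb_j$ on $Y$. Choose $r\geq1$ such that all $rR_j$ have integral vertices, and let $\fa_j$ be the monomial ideal generated by these vertices. Put $\fa=\prod\fa_j$ and $\fb=\prod\fb_j$.

The sheaves
\[
\cO(\kappa k,\kappa,\dots,\kappa)\otimes\fb\quad\text{and}\quad\cO(r\kappa k,r\kappa,\dots,r\kappa)\otimes\fa
\]
are globally generated. To see this, multiply the generators of $\fb_j$ by $\prod_{j'\neq j}(y_1-j')^\kappa$, and argue similarly for $\fa$.

Put $b_0=c=\kappa+1$, and define $M$ by $K_Y+M\sim\cO(b,c,\dots,c)$. Let $H$ be a general member of $|\cO(2M)\otimes\fb^2|$. Let $\pi\colon X\to Y$ be the normalised blow-up of $\fa$, with $\fa\cO_X=\cO_X(-G)$. By the global generation above,
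\[
L=\pi^*(K_Y+\tfrac12H)-G/r
\]
is ample.

Let $\rho\colon X'\to X$ be a resolution, toric in the coordinates $z$ over each centre, on which $\fb$ becomes invertible. The strict transform $H'$ of $H$ is a general member of a free linear system. The exceptional divisor $E_\nu$ over $Y$ has log discrepancy $|\nu|$ with respect to $Y$. Its multiplicity in the pull-back of $\frac12H$ is $\min_{m(\Pi)}\nu$, and its multiplicity in $\rho^*G/r$ is $\min_{m(Q)}\nu-|\nu|$. Thus
\[
K_{X'}+\tfrac12H'=\rho^*L+\sum_\nu(a(\nu)-1)E_\nu.
\]
The $E_\nu$ which appear on $X$ have $a(\nu)=1$. Hence $K_X+\frac12H_X=L$, where $H_X=\rho_*H'$, and the pair $(X,\frac12H_X)$ is log canonical.

For divisible $t$, sections of $tL$ are polynomials of multidegree at most $(tb,tc,\dots,tc)$ whose exponents at the $j$-th centre lie in $tR_j$. For each monomial in $y_2,\dots,y_d$, this prescribes orders of vanishing at most $t\kappa$ at $k$ points of the $y_1$-line. These conditions are independent, so
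\[
L^d=d!\Bigl(bc^{d-1}-\sum_jc^{d-e_j}\Leb(\bR^{e_j}_{\geq0}\setminus R_j)\Bigr).
\]
Finally, normalise $X$ in the double cover of $Y$ defined by $H$. The exceptional multiplicities of $\pi^*H$ are even, so the branch divisor is $H_X$. By \cite[Proposition~5.20]{KM98}, the resulting variety is log canonical. Its canonical class is the pull-back of $L$, so it is ample of volume $2L^d$. Now use \eqref{covolume}.
\end{proof}

\subsection{Construction of toroidal compactifications}

A projective pair $(Z,D)$ is \emph{toroidal} if, near each point $z$, it is analytically the product of $\bC^r$ and an affine toric variety with its boundary, with $z$ lying over the fixed point. We denote the cone of this toric variety by $\sigma_z$. The torus orbits define a partition of $Z$ into connected \emph{strata}. A pair projective over a smooth curve $T$ is \emph{toroidal over $T$} if it has such charts in which the map to $T$ is a coordinate of $\bC^r$. The \emph{index} of $Z$ is the largest multiplicity of a simplicial cone of dimension $\dim\sigma_z$ spanned by edges of some $\sigma_z$.

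For a rational $l$-canonical form $s$ and a valuation $w=c\cdot\ord_F$, where $F$ is a prime divisor over $Z$, put
\[
o_w(s)=c\,(\ord_F(s)+l).
\]
We write $o_F$ when $c=1$. We use three standard facts; see \cite{KKMS}, \cite{AdJ97} and \cite[Expos\'e~VI]{ILO14}. The last two also hold over $T$.
\begin{itemize}
\item[(F1)] A toroidal pair is log canonical and $K_Z+D$ is Cartier. The divisors of log discrepancy zero, called \emph{toroidal divisors}, are given by primitive lattice points of the cones $\sigma_z$, and one point $z$ in each stratum suffices. For $0\neq s\in H^0(l(K_Z+D))$, the function $w\mapsto o_w(s)$ on $\sigma_z$ is a minimum of nonnegative linear functions. In particular, it is superadditive.
\item[(F2)] The normalisation of $Z$ in an \'etale cover of $Z\setminus D$ of degree $g$ is toroidal (Abhyankar's lemma). Locally it is obtained by passing to a sublattice of index at most $g$. It has at most $g$ times as many strata, and the two indices differ by a factor of at most $g^{\dim Z}$.
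\item[(F3)] Let a finite group act on $(Z,D)$, freely outside $D$. Suppose that the stabiliser of each point preserves every local branch of $D$ and acts trivially on the stratum through that point. Then it acts through the torus in a suitable chart, and the quotient is toroidal.
\end{itemize}

\begin{definition}
Let $T$ be a point or a smooth affine curve. A \emph{tower} over $T$ consists of polynomials $f_i,p_i\in\cO(T)[x_1,\dots,x_i]$ for $1\leq i\leq d$. Each is monic in $x_i$, and its degree in $x_i$ is at least $2$ and equals its total degree. With $f_0=1$, we require that
\begin{itemize}
\item[(T1)] the discriminant of $f_i$ with respect to $x_i$ divides a power of $f_{i-1}$;
\item[(T2)] each of $f_i$ and $\prod_{0\leq j<\deg p_i}\partial_{x_i}^jp_i$ divides a power of the other.
\end{itemize}
We put $U_i=\{f_1\cdots f_i\neq0\}\subset T\times\bC^i$.
\end{definition}

The use of iterated discriminants and stable curves below follows Jung's method and \cite{AdJ97,BP96}. Condition (T2) is borrowed from Thom's lemma in real algebraic geometry. It makes the finite quotients in the construction toroidal without further blow-ups.

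\begin{lemma}\label{tower}
For every tower, $U_d$ is the interior of a pair toroidal over $T$. If $T$ is a point and $\deg f_i\leq n$ for all $i$, this pair can be chosen with at most $(3n)^d$ strata, at most $2^d$ edges in each cone, and index at most $\exp(n^C)$.
\end{lemma}

\begin{proof}
We construct compactifications $Z_i$ of $U_i$ inductively, starting with $Z_0=T$.

\emph{Step 1: a stable curve.} By (T1), $f_i$ splits on a connected \'etale Galois cover $U'\to U_{i-1}$, whose group $G$ permutes the roots faithfully. Let $Z'$ be the normalisation of $Z_{i-1}$ in $U'$. The roots and $\infty$ are disjoint sections of $U'\times\bP^1$.

If $\chi$ is a cross-ratio of these sections, then $\chi$ and $1-\chi$ are units on $U'$. So $w(\chi)$ and $w(1-\chi)$ are linear in $w$ on each cone of $Z'$. They agree wherever the first is negative, and they are never both positive. It follows that $w(\chi)$ does not change sign on a cone, so $\chi$ extends to a morphism $Z'\to\bP^1$. Cross-ratios embed the moduli space of stable pointed rational curves in a product of lines \cite{GHP88}. Hence our family extends to a stable pointed curve $W\to Z'$, on which $G$ acts.

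Take as boundary of $W$ the marked sections and the preimage of the boundary of $Z'$. At a node, $W$ has an equation $XY=\varphi$, where $\varphi$ is a ratio of two differences of roots. So $W$ is toroidal over $T$. Its cones over a cone $\sigma$ of $Z'$ are
\begin{equation}\label{cones}
\sigma,\qquad\sigma\times\bR_{\geq0},\qquad\{(w,t)\mid w\in\sigma,\ 0\leq t\leq w(\varphi)\}.
\end{equation}
The labelled dual tree is constant over each stratum $S$ of $Z'$. The strata of $W$ over $S$ correspond to the components, nodes and marked points of a fibre, so there are at most $3\deg f_i$ of them.

\emph{Step 2: the quotient.} We check (F3). Let $g\in G$ fix $z\in W$, with image $z'\in S$. By (F2), $g$ fixes $S$ pointwise and preserves the boundary branches at $z'$. It also preserves the section $\infty$, so it cannot exchange the two branches at a node. Hence it preserves the boundary branches at $z$. If $z$ is a node or a marked point, its stratum maps isomorphically to $S$, and we are done.

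Otherwise, let $\Gamma$ be the component of the fibre through $z$. Then $g$ fixes $z$ and the special point $\infty_\Gamma\in\Gamma$ leading to $\infty$. We find a third fixed point. Let $\mathcal R$ be the set of roots which do not specialise to $\infty_\Gamma$ when the other components are contracted. By (T2), there is a largest $j<\deg p_i$ such that $\partial_{x_i}^jp_i$ has a root in $\mathcal R$.

Choose roots $\xi,\xi'\in\mathcal R$ such that $X=(x_i-\xi)/(\xi'-\xi)$ is a coordinate on $\Gamma$. Up to a factor independent of $X$, the polynomial $\partial^j_{x_i}p_i$ equals
\[
\prod_{\zeta\in\mathcal R}(X-X(\zeta))\prod_{\zeta\notin\mathcal R}(1-X/X(\zeta)),
\]
where $\zeta$ runs over its roots with multiplicity. This expression has regular coefficients at $z'$. Its reduction at $z'$ has degree equal to the number of roots in $\mathcal R$. If this degree were at least $2$, the derivative would have a nonconstant reduction, and so a root in $\mathcal R$. This contradicts the choice of $j$.

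Thus $\partial^j_{x_i}p_i$ has exactly one root in $\mathcal R$. That root is fixed by $g$ and gives a third fixed point on $\Gamma$. So $g$ acts trivially on $\Gamma$ and on $S$. Having finite order, it acts trivially on the stratum through $z$. By (F3), $Z_i=W/G$ is toroidal over $T$, with interior $U_i$.

\emph{Step 3: the bounds.} Let $T$ be a point. The group $G$ is transitive on the strata of $Z'$ over a stratum of $Z_{i-1}$. So the number of strata grows by a factor of at most $3n$ at each step. The bound on edges follows from \eqref{cones}.

Let $E_i\geq1$ be the least number which bounds the index of $Z_i$ and satisfies $|\ord_F\psi|\leq E_i\deg\psi$ for all boundary divisors $F$ of $Z_i$ and all nonzero $\psi\in\bC[x_1,\dots,x_i]$. Suppose that a nonzero function $\psi$ on $U'$ is a polynomial of degree $t$ in $x_1,\dots,x_{i-1}$ and the roots. Permuting the roots in all ways, we get a monic equation for $\psi$ over $\bC[x_1,\dots,x_{i-1}]$ with coefficients of degree at most $n!\,t$. Its Newton polygon gives
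\[
|\ord_{F'}\psi|\leq2(n!)^2E_{i-1}t
\]
for every boundary divisor $F'$ of $Z'$.

This bounds the values of $w(\varphi)$ on the edges of $\sigma$ in \eqref{cones}, and hence the index of $W$. A vertical boundary divisor of $W$ gives the Gauss extension of some $\ord_{F'}$ in a coordinate $X$ as above. So the same estimate, applied to the coefficients in $X$, bounds the order of a polynomial along it. Along a marked section the order is bounded by the degree. With (F2), we obtain $E_i\leq(n!)^CE_{i-1}^2$, and therefore $E_d\leq\exp(n^C)$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem~\ref{existence}}

By Proposition~\ref{varieties}, our task is to express a given number through few values of $\mu$. We begin with approximation, which is where the dimension enters. Fix an integer $\kappa$ such that
\begin{equation}\label{kappa}
\kappa\geq4d^2+4d+4,\qquad 2^\kappa\geq4(1+\alpha)\max(\gamma_2,\gamma_d).
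\end{equation}

\begin{lemma}\label{approximation}
Let $e\in\{2,d\}$, let $N\geq16$ be an integer, and put $\eta=(2A_{e-1}(N))^{-\kappa}$. For every $x\in[0,N^{-\kappa}]$ there is a closed system $\cW$ of dimension $e$ with $|x-\mu(\cW)|\leq\eta$ and $h(\cW)\leq\eta^{-C}$.
\end{lemma}

\begin{proof}
For every $r\geq1$ there is a lexicographically strictly decreasing sequence $u_0,\dots,u_{\ell-1}$ in $\bZ_{>0}^r$ with
\[
\|u_i\|\leq2^iN\quad\text{and}\quad2^\ell N\geq A_r(N).
\]
For $r=1$, take $N,N-1,\dots,1$. To pass from $r$ to $r+1$, let the first coordinate run from $N$ down to $1$. For each value, let the other coordinates run through a sequence for $r$, starting from the current bound $2^iN$. At the end the bound is at least $A_r^{\circ N}(N)\geq A_{r+1}(N)$.

Fix such a sequence with $r=e-1$. Starting from $\cW_0=\emptyset$, we construct systems $\cW_{i+1}=\cW_i\cup\{(u_i,M_i)\}$ such that $\rho_i=x-\mu(\cW_i)$ satisfies
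\begin{equation}\label{greedy}
0\leq\rho_{i+1}\leq\rho_i^{3/2},\qquad\|u_i\|\leq M_i\leq2/\rho_i.
\end{equation}
We stop as soon as $\rho_i\leq\eta$. As $N\geq16$, \eqref{greedy} gives $\rho_i\leq(2^{i+1}N)^{-\kappa}$ for $i\geq1$. So we stop after at most $\ell$ steps.

Suppose that $\rho=\rho_i>\eta$. Put $U=2^iN$ and $u=u_i$, so that $\rho\leq U^{-\kappa}$. For real $M>0$, let $g(M)$ be the increase of $\mu$ caused by adding $(u,M)$ to $\cW_i$. Comparing simplices gives
\[
g(M)\leq1/M,\qquad0\leq g(M')-g(M)\leq1/M'-1/M\quad(M'\leq M).
\]

For a lower bound, put $y=(U^{e-2},\dots,U,1)$ and $s=\langle u,y\rangle+1\leq U^e$. Each earlier $u_j$ is lexicographically larger than $u$ and has entries in $[1,U]$, so $\langle u_j,y\rangle\geq s$. Hence $(y/s,0)+\bR_{\geq0}^e$ is disjoint from the region measured by $\mu(\cW_i)$. The new vector cuts from it a simplex of normalised volume at least $s^{-e}U^{1-e}/M$. Therefore
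\[
g(M)\geq U^{-a}/M,\qquad a=e^2+e.
\]

Let $t$ be the first coordinate of $u$. Take for $M_i$ the least positive integer $M\equiv1\pmod t$ with $g(M)\leq\rho$. Then $(u,M)$ is primitive and $M\geq U^{-a}/\rho\geq2U$. By minimality $g(M-t)>\rho$, which gives $M\leq2/\rho$. It also gives
\[
\rho-g(M)<g(M-t)-g(M)\leq\frac{2U}{M^2}\leq2U^{2a+1}\rho^2\leq\rho^{3/2},
\]
since $\kappa\geq4a+4$. This proves \eqref{greedy}.

When we stop, $h\leq\prod\rho_i^{-2}\leq\eta^{-6}$ by \eqref{greedy}, the product being over the steps taken. Now add the $e$ vectors with one coordinate $\lceil e/\eta\rceil$ and all others $1$. This closes the system and increases $\mu$ by at most $\eta$.
\end{proof}

For exact values we use integers with densely spaced divisors, as is usual for Egyptian fractions. The additional difficulty is that the vectors must be primitive. Let $G$ be the product of the odd positive integers below $440$. We have:
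\begin{itemize}
\item[$(*)$] If $B\in\bN$ and $48\leq u<432\cdot9^B$, then $[u,7u/6]$ contains a divisor of $G9^B$ in each odd class modulo $8$.
\end{itemize}
Indeed, write $u=9^ju'$ with $48\leq u'<432$, and multiply a suitable odd integer in $[u',u'+8)$ by $9^j$.

\begin{lemma}\label{window}
Let $n\geq1$ and let $D$ be a positive odd multiple of $G9^n$. Suppose that $X\in\frac1D\bZ$ and
\[
\tfrac32\cdot4^n\leq D(X-2^{-n})\leq3\cdot4^n.
\]
Then $X=\mu(\cW)$ for a closed system $\cW$ of dimension $2$.
\end{lemma}

\begin{proof}
Put $p_i=2^{n-i}$ and $q_0=1$. We choose positive divisors $\delta_1\geq\dots\geq\delta_n$ of $D$, and put
\[
t_i=D/\delta_i,\qquad q_i=\frac{q_{i-1}+t_i}2,\qquad S_i=2^{-n}+\sum_{j=1}^i\frac1{p_{j-1}t_j}.
\]
If $q_0,\dots,q_{n-1}$ are odd integers, then $\cW=\{(p_i,q_i)\}$ is a closed system. Lemma~\ref{chain} applies with $z_i=1/t_i$ for $i\geq1$, and gives $\mu(\cW)=S_n$.

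Put $y_i=p_iS_i$ and $T_i=Dp_i(X-S_i)$. Then $y_0=1$, $T_0\in\bZ$, and
\[
y_i=\frac{y_{i-1}+1/t_i}2,\qquad T_i=\frac{T_{i-1}-\delta_i}2.
\]
Let $\theta_i=12\cdot8^{n-1-i}$. For $0\leq i<n$ we arrange that
\begin{equation}\label{invariant}
q_i\text{ is odd},\qquad y_i\equiv q_i\pmod8,\qquad\theta_i\leq T_i\leq2\theta_i,
\end{equation}
where congruences are $2$-adic. This holds for $i=0$.

Assume it for $i-1$. The first two conditions hold for $i$ provided that
\[
t_i\equiv q_{i-1}\pmod4,\qquad t_i-1/t_i\equiv y_{i-1}-q_{i-1}\pmod{16}.
\]
For odd $t$, the class of $t-1/t$ modulo $16$ is $0$ if $t\equiv\pm1\pmod8$, and is $8$ otherwise. Both cases occur within each odd class modulo $4$. So these requirements prescribe one odd class modulo $8$ for $t_i$, and hence for $\delta_i$.

The third condition asks that $\delta_i\in[u,u+2\theta_i]$, where $u=T_{i-1}-4\theta_i\in[4\theta_i,12\theta_i]$. By $(*)$, a suitable $\delta_i$ exists. It lies in $[4\theta_i,14\theta_i]$, so the $\delta_i$ decrease.

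Finally, $T_{n-1}$ lies in $\bZ[\frac12]$ by the recursion. It equals $2DX-Dy_{n-1}$, which is a $2$-adic unit by \eqref{invariant}. So it is an odd integer in $[12,24]$, and it divides $D$. Taking $\delta_n=T_{n-1}$ gives $T_n=0$, that is, $S_n=X$.
\end{proof}

\begin{lemma}\label{exact}
For every $C_1$ there are integers $K,n_0$ with the following property. Let $n\geq n_0$, and let $x\in(0,4^{-n}]$ be rational with $\den x\leq2^{C_1n}$. Then $x+\frac13+K2^{-n}$ is the sum of the values of $\mu$ on $K+1$ closed systems of dimension $2$.
\end{lemma}

\begin{proof}
We first make the denominator odd. For a positive integer $\delta\equiv-1\pmod3$, the closed system $\{(3,1),(1,(\delta+1)/3)\}$ has $\mu=\frac13+\frac4{3\delta}$ by Lemma~\ref{chain}. Let $2^a$ be the $2$-part of the denominator of $z=x+K2^{-n}$. Then $z-\frac4{3\delta}$ has odd denominator in each of the following cases:
\begin{itemize}
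\item $a=0$ and $\delta$ is odd;
\item $a\geq1$ and $\delta=2^{a+2}\delta'$, with $3\delta'\cdot2^az\equiv1\pmod{2^a}$.
\end{itemize}
There is such a $\delta$ between $3/x$ and $3/x+3\cdot2^{2a+2}$. Replace $x$ by $x-\frac4{3\delta}$. Then $0<x\leq4^{-n}$, and $Q=\den(x+K2^{-n})$ is odd. Moreover $Q\leq2^{C_2n}$ for a positive integer $C_2$ depending only on $C_1$, and not on $K$. Take $K=2C_2+4$ and $n$ large. It remains to write $x+K2^{-n}$ as a sum of $K$ numbers covered by Lemma~\ref{window}.

Put $D^*=G^2Q9^B$ and $\varepsilon_l=2\cdot4^n2^{n(K-1-l)}/D^*$, choosing the integer $B$ so that $x/72\leq\varepsilon_1\leq x/8$. Then $D^*\geq2^{nK}$, so $9^B\geq Q9^n$. Call $D$ admissible if $G9^n\mid D\mid D^*$. Multiply the divisors of $G9^{B-n}$ by $G9^n$ or by $GQ9^n$. By $(*)$, this gives an admissible $D$ in $[u,7u/6]$ whenever
\[
48G9^n\leq u\leq2^{-n}D^*.
\]

Starting from $x_0=x$, we construct $x_l\in[\varepsilon_l,\frac32\varepsilon_l]$ for $1\leq l\leq K-1$. At step $l$ we have $8\varepsilon_l\leq x_{l-1}\leq4^n\varepsilon_l$. Also $\varepsilon_{K-2}\leq x_{l-1}\leq4^{-n}$, so $u=2\cdot4^n/x_{l-1}$ lies in the range above. Take an admissible $D\in[u,7u/6]$. Since $1/D\leq\varepsilon_l/2$, there is $X_l\in\frac1D\bZ$ with
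\[
x_l:=x_{l-1}-(X_l-2^{-n})\in[\varepsilon_l,\tfrac32\varepsilon_l].
\]
Then $x_l\leq\frac3{16}x_{l-1}$, so $D(X_l-2^{-n})$ lies between $\frac{13}8\cdot4^n$ and $\frac73\cdot4^n$. Thus Lemma~\ref{window} applies to $X_l$.

The last term is
\[
X_K:=x_{K-1}+2^{-n}=x+K2^{-n}-\sum_{l<K}X_l\in\frac1{D^*}\bZ.
\]
Since $2\cdot4^n\leq D^*x_{K-1}\leq3\cdot4^n$, Lemma~\ref{window} applies to it with $D=D^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence}]
Put $J(N)=[\frac12N^{-\kappa},N^{-\kappa}]$. Lemma~\ref{approximation} and \eqref{kappa} have two consequences.
\begin{itemize}
\item[(a)] If $x\in J(N)$ with $N\geq16$, and $N'=A_{e-1}(N)$, then there is a closed system $\cW$ of dimension $e$ with $x-\gamma_e\mu(\cW)\in J(N')$ and $h(\cW)\leq(N')^C$. For this, approximate $(x-\frac34(N')^{-\kappa})/\gamma_e$.
\item[(b)] Let $K_0=(1+\alpha)16^\kappa$. If $x\in[1,1+\alpha]$, then there is a closed system $\cW$ of dimension $d$ with $x-K_0\gamma_d\mu(\cW)\in J(16)$ and $h(\cW)\leq C$. For this, approximate $(x-\frac3416^{-\kappa})/(K_0\gamma_d)$ with $N=16$.
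\end{itemize}

Let $K$ and $k_0$ be constants to be fixed below. Put $k=\lambda_d(q)+k_0$ and $n=A_{d-1}^{\circ k}(16)$, so that $n\geq q$. We use $K_0+k$ systems of dimension $d$ and $K+2$ systems of dimension $2$. Choose an integer $b$ such that
\[
x:=\alpha b-\frac pq-(K_0+k)\beta_d-(K+2)\beta_2-\gamma_2\bigl(\tfrac13+K2^{-n}\bigr)\in[1,1+\alpha].
\]
Apply (b), taking $K_0$ copies of the system. Then apply (a) $k$ times with $e=d$, and once with $e=2$. The remainder lies in $J(2^n)$. Write it as $\gamma_2x'$, so that $0<x'\leq4^{-n}$.

There are at most $C\log n$ systems of the first two kinds, and each has $h\leq n^C$. The last system has dimension $2$ and $h\leq2^{Cn}$. Lemma~\ref{denominators} therefore gives $\den x'\leq2^{C_1n}$, where $C_1$ depends only on $d$, and not on $K$ or $k_0$. Fix $K$ and $n_0$ by Lemma~\ref{exact} for this $C_1$, and take $k_0=n_0$. That lemma provides the remaining $K+1$ systems. Altogether,
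\[
\alpha b-\sum_j\bigl(\beta_{e_j}+\gamma_{e_j}\mu(\cW_j)\bigr)=\frac pq.
\]
The number of systems is at most $\lambda_d(q)+C$, while $b\geq p/(\alpha q)$. So Proposition~\ref{varieties} applies once $p/q$ exceeds a suitable constant multiple of $\lambda_d(q)$.
\end{proof}

\subsection{Proof of Theorem~\ref{sparse}}

We use three results of Hacon, M\textsuperscript{c}Kernan and Xu.
\begin{itemize}
\item[(H1)] \cite[Theorem~1.3]{HMX14} There is an integer $m=m(d,I)$ such that $|\lfloor m(K_X+B)\rfloor|$ is birational for every projective log canonical pair of dimension $d$ with coefficients in $\cC_I$ and $K_X+B$ big. In particular, $\vol(K_X+B)\geq m^{-d}$.
\item[(H2)] \cite[Lemma~3.2]{HMX13} Let $M$ be a free Cartier divisor defining a birational morphism on a smooth projective $d$-fold $X$, and put $H=2(2d+1)M$. Then $D\cdot H^{d-1}\leq2^d\vol(K_X+D+H)$ for every reduced divisor $D$.
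\item[(H3)] \cite[Theorem~1.8]{HMX13} If a log canonical pair $(X,B)$ is projective and has simple normal crossings over a smooth variety $T$, then $\vol(K_{X_t}+B_t)$ does not depend on $t\in T$.
\end{itemize}

Let $(Z,D)$ be toroidal of dimension $d$, with interior $V$. A \emph{set of conditions} is a finite set $P$ of valuations $c\cdot\ord_F$, where $F$ is a toroidal divisor and $c\geq I$ is an integer. Put
\[
R_l(P)=\{s\in H^0(l(K_Z+D))\mid o_w(s)\geq Il\text{ for all }w\in P\}.
\]
Let $\vol(P)$ be the volume of the graded linear series $R(P)=\bigoplus R_l(P)$. Let $\cV(Z)$ be the set of all values $\vol(P)$.

\begin{lemma}\label{conditions}
\begin{itemize}
\item[(1)] Let $(X,B)$ be a projective log smooth pair with coefficients in $\cC_I$, birational to $Z$. Suppose that every prime divisor of $V$ is a divisor on $X$ which is not a component of $B$. Then the log canonical ring of $(X,B)$ is $R(P)$ for some $P$.
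\item[(2)] Every $R(P)$ arises in this way. In particular, $\cV(Z)$ depends only on $V$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) An $l$-canonical form $s$ lies in the log canonical ring exactly when $o_F(s)\geq l(1-b_F)$ for all prime divisors $F\subset X$, where $b_F$ is the coefficient of $F$ in $B$. Such a form is regular on $V$ and has $o_F(s)\geq0$ for all $F$ over $X$. So it is a section of $l(K_Z+D)$. Conversely, a section of $l(K_Z+D)$ has $o_F(s)\geq l$ for every non-toroidal $F$, because log discrepancies of $(Z,D)$ are integers. Hence we may take for $P$ the valuations $c\cdot\ord_F$ with $F\subset X$ toroidal and $b_F=1-I/c$.

(2) Take a toroidal log resolution which extracts all divisors $F$ occurring in $P$. Give $F$ the coefficient $1-I/c$, where $c$ is least with $c\cdot\ord_F\in P$. Give the other divisors over $D$ the coefficient $1$, and apply the proof of (1).
\end{proof}

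\begin{proposition}\label{models}
For every integer $v\geq2$ there is a list of at most $\exp(v^C)$ toroidal pairs $(Z,D)$ such that the sets $\cV(Z)$ cover $\Vol(d,\cC_I)\cap(0,v]$. Each pair has at most $v^C$ strata, at most $2^d$ edges in each cone, and index at most $\exp(v^C)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a cover of a tower.} Let $(X,B)$ have volume in $(0,v]$, and put $L=K_X+B$. Passing to a log resolution and adding the reduced exceptional divisor does not change the log canonical ring. So we may assume that $(X,B)$ is log smooth and that the moving part $|M|$ of $|\lfloor mL\rfloor|$ is free. Then $d+1$ general members of $|M|$ define a morphism $\pi\colon X\to\bP^d$ of degree $M^d\leq m^dv$. Its ramification divisor is $R\sim K_X+(d+1)M$.

Write $E\lesssim E'$ if $E'-E$ is $\bQ$-linearly equivalent to an effective divisor. We have
\[
M\lesssim mL,\qquad K_X\lesssim L,\qquad R\lesssim L+(d+1)M,\qquad B\lesssim L+(d+1)M.
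\]
The support $E$ of $B+R$ satisfies $E\leq(I+1)B+R$. Hence $K_X+E+2(2d+1)M\lesssim CL$, and (H2) gives $E\cdot M^{d-1}\leq Cv$. So the divisorial part $\Delta$ of $\pi(E)$ has degree at most $Cv$. By purity of the branch locus, the finite part of the Stein factorisation of $\pi$ is \'etale outside $\Delta$.

Let $p_d$ be an affine equation of $\Delta$, multiplied by two general linear polynomials. After a linear change of coordinates it is monic in $x_d$, of degree equal to its total degree. Let $f_d$ be the monic squarefree part of the product in (T2). Repeat this with the discriminant of $f_d$, in the variables $x_1,\dots,x_{d-1}$, and continue. We obtain a tower over a point, with all degrees at most $v^C$, such that $U_d\cap\Delta=\emptyset$.

Let $V\to U_d$ be the induced connected \'etale cover. Lemma~\ref{tower} and (F2) give a toroidal compactification $Z$ of $V$ with the stated bounds. By Lemma~\ref{conditions}(1), $\vol(L)\in\cV(Z)$.

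\emph{Step 2: the list.} Fix the degrees of the $f_i$ and $p_i$. Each divisibility in (T1) and (T2) can be written as an identity $gg'=f^t$, with an auxiliary polynomial $g'$ and a fixed $t\leq v^C$. Thus towers with these degrees are parametrised by an affine algebraic set, defined by equations of degree at most $v^C$ in at most $v^C$ variables. By B\'ezout's inequality, it has at most $\exp(v^C)$ irreducible components.

Choose one tower in each component, for each choice of degrees. Put on the list the compactifications of all connected \'etale covers of its $U_d$ of degree at most $m^dv$. The maps $U_i\to U_{i-1}$ are fibre bundles whose fibres are punctured lines. So $\pi_1(U_d)$ is generated by $\sum\deg f_i$ elements, and there are at most $\exp(v^C)$ such covers.

\emph{Step 3: deformation.} Join the tower of Step 1 to the chosen tower in its component by an irreducible curve, and normalise this curve. We get a tower over a smooth affine curve $T$, whose fibres over points $t_0,t_1$ are these two towers. The fundamental group of its total space is $\pi_1(U_{d,t_0})\rtimes\pi_1(T)$, since $T$ is aspherical with free fundamental group. A subgroup of finite index in the finitely generated group $\pi_1(U_{d,t_0})$ is normalised by a subgroup of finite index in $\pi_1(T)$. So, after a finite \'etale base change, $V$ extends to an \'etale cover of the total space.

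By Lemma~\ref{tower} and (F2), this cover has a compactification toroidal over $T$. A toroidal resolution \cite{KKMS,Niz06} makes it a simple normal crossing pair over $T$. After another finite \'etale base change, its strata have connected fibres.

By Lemma~\ref{conditions}, $\vol(L)=\vol(P)$ for a set of conditions $P$ on the fibre over $t_0$. The divisors in $P$ are extracted by successive blow-ups of strata \cite[Lemma~2.45]{KM98}, and we perform these in the family. With the coefficients of Lemma~\ref{conditions}(2), we obtain a family to which (H3) applies. Applying Lemma~\ref{conditions}(1) over $t_1$, we find that $\vol(L)\in\cV(Z')$ for a member $Z'$ of the list.
\end{proof}

A sequence $(j_i,u_i)$ in $\{1,\dots,k\}\times\bN^r$ is \emph{bad} if there are no $i<i'$ with $j_i=j_{i'}$ and $u_i\leq u_{i'}$ coordinatewise. We call $j_i$ the \emph{colour} of a term. The following bound is of a known type \cite{McA84,FFSS11}. We prove the form that we need.

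\begin{lemma}\label{dickson}
Fix integers $r\geq1$ and $c\geq2$. There is an integer $C'=C'(r,c)$ with the following property. Let $N\geq\max(k,r,2)$, and let $(j_i,u_i)_{1\leq i\leq\ell}$ be a bad sequence with $\|u_i\|\leq N^{c^i}$. Then
\[
N^{c^{\ell+1}}\leq A_r^{\circ C'k}(N).
\]
\end{lemma}

\begin{proof}
For $r\geq0$, let $\Theta_r(k,N)$ be the supremum of $N^{c^{\ell+1}}$ over such sequences. We prove the lemma by induction on $r$, together with
\begin{equation}\label{theta}
\Theta_r(N,N)\leq A_{r+1}^{\circ C'}(N).
\end{equation}
The constant $C'$ may grow during the proof. For $r=0$ we have $\ell\leq N$, which gives \eqref{theta}.

Let $r\geq1$. Let $1=i_1<\dots<i_t$ be the indices at which a colour first appears, so that $t\leq k$. Put $i_{t+1}=\ell+1$ and $M_a=N^{c^{i_a}}$. A term with $i_a<i<i_{a+1}$ does not dominate the first term of its colour, so it has a coordinate smaller than $M_a$. Delete this coordinate, and add its position and value to the colour.

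The terms between $i_a$ and $i_{a+1}$ then form a bad sequence in $\bN^{r-1}$ with at most $krM_a\leq M_a^3$ colours. Its $h$-th term has norm at most $M_a^{c^h}$. By induction,
\[
M_{a+1}\leq\Theta_{r-1}(M_a^3,M_a^3)\leq A_r^{\circ C'}(M_a).
\]
As $M_1=N^c$, the lemma follows. Finally, $N\leq A_{r+1}(N)$ gives $A_r^{\circ C'N}(N)\leq A_{r+1}((C'+1)N)$, and this implies \eqref{theta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sparse}]
Let $x\in\Sigma(d,I)\cap(0,v]$. By (H1), it is a sum of at most $m^dv$ volumes. By Proposition~\ref{models}, $x=\vol(P)$ for a set of conditions on a disjoint union $Z$ of at most $m^dv$ members of the list, with positive volume on each component. There are at most $\exp(v^C)$ such unions.

\emph{Step 1: coordinates.} For each union, take one cone for each stratum. Cover these cones by $k\leq v^C$ simplicial cones spanned by their edges. The product $J$ of their multiplicities is at most $\exp(v^C)$. For each positive integral multiple $w$ of the valuation of a toroidal divisor, fix one of these cones, with number $j(w)$, and an expression
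\[
w=\frac1J\sum_in_i(w)\rho_i,\qquad n_i(w)\in\bN,
\]
in its primitive generators $\rho_i$. Adding zero entries, we regard $n(w)$ as an element of $\bN^d$. The pair $(j(w),n(w))$ determines $w$.

Write $w\preceq w'$ if $j(w)=j(w')$ and $n(w)\leq n(w')$. In this case $o_w\leq o_{w'}$ by (F1). So only the minimal elements of $P$ affect $R(P)$. List them as $w_1,w_2,\dots$, with $\|n(w_i)\|$ nondecreasing.

\emph{Step 2: truncation.} Let $P'=\{w_1,\dots,w_t\}$, and suppose that $\|n(w_i)\|\geq M>mIJ$ for all $i>t$. We claim that
\begin{equation}\label{tail}
(1-mIJ/M)^d\vol(P')\leq x\leq\vol(P').
\end{equation}
The second inequality is clear. For the first, let $(X,B)$ be the pair attached to $P$ by Lemma~\ref{conditions}(2). Replace its coefficients $1$ by $1-I/c'$, with $c'$ so large that the log canonical divisor stays big. The new pair is klt. So (H1) gives a form $s_0\in R_m(P)$, nonzero on each component, with $o_F(s_0)>0$ for every prime divisor $F$ over $Z$. These numbers are integers, and superadditivity gives
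\[
o_w(s_0)\geq\|n(w)\|/J.
\]
Consequently, multiplication by $s_0^a$ embeds $R_l(P')$ in $R_{l+am}(P)$ whenever $aM/J\geq I(l+am)$. Take the least such $a$ and let $l\to\infty$. Then $l/(l+am)$ tends to $1-mIJ/M$, which proves \eqref{tail}.

\emph{Step 3: the intervals.} Let $N_0=\max(N,\lceil\exp(v^C)\rceil)$. We take $C$ so large that $N_0$ exceeds the number of unions $Z$, and also $2^dk$ and $2dvmIJ$ for each of them. Put $c=2d+6$ and $N_i=N_0^{c^i}$.

Let $t\geq0$ be largest such that $w_1,\dots,w_t$ exist and $\|n(w_i)\|\leq N_i$ for all $i\leq t$. Apply \eqref{tail} with $M=N_{t+1}$. It gives $\vol(P')\leq2v$, and then
\[
\vol(P')-N_0/N_{t+1}\leq x\leq\vol(P').
\]
So $x$ lies in an interval determined by $(Z,w_1,\dots,w_t)$. For given $t$, the number of these data is at most
\[
N_0\prod_{i=1}^tN_i^{d+1}\leq N_t^{2d+3}.
\]
The total length of the intervals is therefore at most
\[
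\sum_{t\geq0}N_t^{2d+4}/N_{t+1}=\sum_{t\geq0}N_t^{-2}\leq1/N.
\]

\emph{Step 4: their number.} Delete a largest coordinate from $n(w_i)$. Colour the resulting vector by $j(w_i)$ and the position of the deleted coordinate. This gives a sequence in $\bN^{d-1}$ with $dk$ colours. It is bad, because the deleted coordinates are nondecreasing and the $w_i$ are pairwise incomparable.

Let $\ell$ be the largest value of $t$ that occurs, and let $k$ now be the largest number of cones for any union. By Lemma~\ref{dickson}, $\ell$ is finite and the number of intervals is at most
\[
\sum_{t\leq\ell}N_t^{2d+3}\leq N_{\ell+1}\leq A_{d-1}^{\circ C'dk}(N_0).
\]
Since $k\leq v^C$ and $N_0\leq A_{d-1}^{\circ v^C}(N)$, the theorem follows after enlarging $C$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{gaps}}

Let $C$ be as in Theorem~\ref{sparse}, and take $N=2$. For each integer $v\geq2$, the set $\cA\cap(0,v]$ is covered by at most
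\[
R:=A_{d-1}^{\circ v^C}(2)=A_d(v^C+1)
\]
intervals of total length at most $1/2$.

\begin{proof}[Proof of Theorem~\ref{main}]
The upper bound is Theorem~\ref{existence}. For the lower bound, suppose that $\lambda_d(q)\geq v^C+3$. Then $q>A_d(v^C+2)>2R$. The intervals contain at most $q/2+R<q$ points of $\frac1q\bZ$, whereas $(v-1,v]$ contains $q$ of them. Hence $\tau(\cA,q)>v-1$. Take the largest such $v$ and enlarge $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gaps}]
The complement of the intervals in $(v-1,v)$ has measure at least $1/2$ and at most $R+1$ components. So $g(v)\geq1/(2R+2)$, which gives the lower bound. For the upper bound, enlarge $C$ and apply Theorem~\ref{existence} with $q=A_d(\lfloor v/C\rfloor)$.
\end{proof}

\section{Further discussions}

Taking products with a fixed curve places a multiple of $\Vol(d,\{0\})$ inside $\Vol(d+1,\{0\})$. Products of this kind carry the surface results of \cite{Shao} to higher dimensions. Our estimates show that there is no comparison in the other direction.

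\begin{corollary}
Let $d\geq2$ and $I\geq1$. There is no rational number $t>0$ such that $t\cdot\Vol(d+1,\{0\})\subset\Sigma(d,I)$.
\end{corollary}
\begin{proof}
Suppose that $t$ exists, and let $a$ be its numerator. Theorem~\ref{existence} in dimension $d+1$ gives $\tau(\Sigma(d,I),q)=O(\lambda_{d+1}(aq))$. Since
\[
\lambda_{d+1}(aq)\leq1+\lambda_{d+1}(\lambda_d(aq))=O(\log\lambda_d(q)),
\]
this contradicts the lower bound in Theorem~\ref{main}.
\end{proof}

The exponent in Theorem~\ref{main} comes from the number of strata in Proposition~\ref{models}. Our construction uses only linearly many points in terms of the volume, and we expect this to be the true order.

\begin{question}\label{linear}
Is $\tau(\Vol(d,\{0\}),q)$ bounded below by a positive constant times $\lambda_d(q)$ for large $q$?
\end{question}

Theorem~\ref{sparse} shows that long gaps exist, but it does not locate them. In particular, it does not bound from below the gap which follows a prescribed number. By \eqref{tail}, the missing ingredient is arithmetic information about the numbers $\vol(P')$.

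\begin{question}
For an integer $v\geq2$, is the distance from $v$ to the next larger element of $\Vol(d,\{0\})$ at least $1/A_d(v^C)$, for some $C=C(d)$?
\end{question}

By Corollary~\ref{gaps}, no function from a lower level of the hierarchy could replace $A_d$ here.

\end{document}
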